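\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\Ok{{\mathcal O}}
\def\Ow{\widetilde{\mathcal O}}
\def\I{{\mathcal I}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\m{{\mathfrak m}}
\def\dbar{\bar\partial}
\def\w{\wedge}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\im{\operatorname{im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Bounded holomorphic extension]{A finite criterion for bounded holomorphic extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be an arbitrary analytic variety near the closure of a strictly pseudoconvex domain $D$. We show that there is a number $k$ such that a function on $Z\cap D$ has a bounded holomorphic extension to $D$ if and only if its restrictions to sets of $k$ points have uniformly bounded ones. In strictly convex domains we also describe the traces of the Bergman spaces, allowing $Z$ to be non-reduced. As a consequence, the Arveson--Douglas conjecture holds in the Bergman space of the ball for every polynomial ideal, homogeneous or not.
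\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a bounded strictly pseudoconvex domain in $\C^n$ with smooth boundary, and let $Z$ be an analytic subset of a neighborhood of $\overline D$. A function $\phi$ on $Z\cap D$ is strongly holomorphic if near each point it is the restriction of a holomorphic function in $\C^n$. By Cartan's Theorem~B it then extends holomorphically to $D$. For $Z$ of pure dimension Andersson \cite{A2}, generalizing a theorem of Tsikh, showed that a meromorphic $\phi$ is strongly holomorphic precisely when $(f-\dbar)(\phi R)=0$. Here $f$ is a free resolution of $\Ok_Z$ and $R$ is its residue current \cite{AW}. This settles when an extension exists. We ask when there is a \emph{bounded} one. The classical result is due to Henkin \cite{He}:
\smallskip

{\it If $Z$ is smooth and meets $\partial D$ transversally, then there is a bounded linear extension operator $H^\infty(Z\cap D)\to H^\infty(D)$.}
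\smallskip

Transversality can be dispensed with, see \cite{HL}, but singularities on $\partial D$ are a real obstruction, see \cite{DM}.

\begin{ex}
Let $D$ be the unit ball in $\C^2$ and let $Z$ consist of the lines $z_2=0$ and $z_2=1-z_1$. Then $Z\cap D$ is a disjoint union of two discs. The function that is $0$ on one disc and $1$ on the other has no bounded extension, since the Kobayashi distance from $(t,0)$ to $(t,1-t)$ tends to $0$ as $t\to1$.
\end{ex}

For singular hypersurfaces transversal to the boundary of a strictly convex domain, Alexandre and Mazzilli \cite{AM} found necessary conditions in terms of divided differences. For $n=2$ they showed that these give extensions in $L^p$, $p<\infty$, or in $BMO$. As far as we know, no characterization of the traces of $H^\infty(D)$ was available for general $Z$.

In this paper we give one, with no assumption on the singularities or the dimension of $Z$, or on how it meets the boundary. For any function $\phi$ on $Z\cap D$ let
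$$
\|\phi\|_{(k)}=\sup_{S\subset Z\cap D,\ \#S\le k}\ \inf\big\{\sup_D|F|;\ F\in H^\infty(D),\ F=\phi\text{ on }S\big\}.
$$

\begin{thm}\label{main}
There are numbers $k$ and $C$, depending only on $D$ and $Z$, such that a function $\phi\colon Z\cap D\to\C$ is the restriction of a function in $H^\infty(D)$ if and only if $\|\phi\|_{(k)}<\infty$. The extension can be given by a linear operator $E$ with $\sup_D|E\phi|\le C\|\phi\|_{(k)}$.
\end{thm}

We do not assume that $\phi$ is holomorphic, so the theorem contains a criterion for strong holomorphicity that involves only the values of $\phi$. It is a holomorphic counterpart of Fefferman's finiteness theorem \cite{Fe} for Whitney's extension problem. In the unit ball $\B$ the condition can be written out.

\begin{cor}\label{pick}
Let $D=\B$ and let $k$ be as above. Then $\phi$ extends to a function in $H^\infty(\B)$ if and only if there is a constant $c$ such that the matrices
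$$
\Big(\frac{c^2-\phi(x_i)\overline{\phi(x_j)}}{1-\langle x_i,x_j\rangle}\Big)_{i,j=1}^k,\qquad x_1,\ldots,x_k\in Z\cap\B,
$$
are all positive semidefinite.
\end{cor}

Theorem~\ref{main} rests on a localization principle that holds for non-reduced spaces and other norms as well. Assume that $D=\{\rho<0\}$ is strictly convex, i.e., $\rho$ is smooth with positive definite real Hessian near $\overline D$. Let $\delta=-\rho$ and
\begin{equation}\label{metric}
|X|_\zeta^2=\frac{|\partial\rho(\zeta)X|^2}{\delta(\zeta)^2}+\frac{|X|^2}{\delta(\zeta)},\qquad B(\zeta,r)=\{z;\ |z-\zeta|_\zeta<r\}.
\end{equation}
For small $r$ these ellipsoids are comparable to Kobayashi balls. If $\I$ is a coherent ideal sheaf and $\phi$ is a section of $\Ok/\I$ over $D$, let $\|\phi\|_{\zeta,r}$ be the infimum of $\sup|F|$ over all holomorphic $F$ that represent $\phi$ in $B(\zeta,r)$.

\begin{thm}\label{local}
Let $D$ be strictly convex, let $\I$ be a coherent ideal sheaf near $\overline D$, and let $r>0$ be small. Let $1\le p\le\infty$ and $\alpha>-1$. A section $\phi$ of $\Ok/\I$ over $D$ is represented by a holomorphic function in $L^p(\delta^\alpha dV)$ if and only if $\zeta\mapsto\|\phi\|_{\zeta,r}$ is in $L^p(\delta^\alpha dV)$. There is a linear extension operator that is bounded for these norms.
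\end{thm}

For smooth transversal $Z$ and $p<\infty$ the traces are well known, see \cite{Be}. The operator in Theorem~\ref{local} is explicit enough to give the following result. Let $A^2$ be the Bergman space of $\B$ and let $A^2_\I$ be the subspace of sections of $\I$. Let $P$ be the orthogonal projection onto $A^2\ominus A^2_\I$, and put $M_j=Pz_jP$.

\begin{thm}\label{AD}
Let $\I$ be a coherent ideal sheaf near $\overline\B$ with zero set $Z$. Then the commutators $[M_i,M_j^*]$ are in the Schatten class $\mathcal S_p$ for every $p>\dim(Z\cap\B)$. If $\I$ is generated by a polynomial ideal $I$, then $A^2_\I$ is the closure of $I$ in $A^2$.
\end{thm}

For homogeneous ideals this is the conjecture of Arveson \cite{Ar} and Douglas \cite{Do}. That case is the subject of the recent preprint \cite{DFT}, which draws on \cite{AW} and on Hilbert schemes. What is new here is the case of arbitrary ideals. Earlier results include principal ideals \cite{DW}, and varieties that are smooth along the sphere and transversal to it \cite{DTY}, \cite{EE}.

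Let us sketch the proofs. When $B(\zeta,r)$ is rescaled to the unit ball and $\zeta\to\partial D$, the ideal $\I$ degenerates. By Hironaka's flattening theorem it does so in finitely many flat families. This gives one resolution of $\I$, with norms that depend on $\zeta$, which is exact with uniform bounds on all the ellipsoids. We use it to replace the current $\phi R$ by a smooth form of size $\|\phi\|_{\zeta,r}$, supported within bounded Kobayashi distance of $Z$. This form is inserted in an interpolation formula of the type in \cite{A1} and \cite{AW}. The idea of gluing local data on such ellipsoids occurs, for hypersurfaces, in \cite{AM}. The invariant gradient of the resulting extension decays exponentially with the distance to $Z$, and therefore the extension is bounded. A second use of flatness shows that the local norms are detected by finite sets.

\begin{remark}
The number $k$ comes from compactness arguments, and we have no explicit bound for it. We prove Theorem~\ref{AD} for the Bergman space only.
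\end{remark}

\section{Some weighted integral formulas}\label{prel}

In Sections~\ref{prel}--\ref{finite}, $D$ is strictly convex and $\Omega$ is a convex neighborhood of $\overline D$, which we may shrink finitely many times. We assume that $0\in D$ and $\delta\le1$. The estimates in this section hold with the same constants if $\rho$ is replaced by $\rho+\tau$ for small $\tau>0$.

By Taylor's formula there is $0<r_0<1$ such that $B(\zeta,4r_0)\subset D$, and such that for $z$ in this ellipsoid $\delta(z)$ and $|\cdot|_z$ differ from $\delta(\zeta)$ and $|\cdot|_\zeta$ by at most a factor $2$. We measure forms at $\zeta$ in the norm induced by \eqref{metric}. The volume form of this metric is comparable to $d\mu=\delta^{-n-1}dV$. For $\zeta,z\in D$ put
$$
\eta=\zeta-z,\qquad v=\delta(\zeta)+\partial\rho(\zeta)\eta,\qquad\lambda=|v|/\delta(\zeta).
$$
By convexity $2\operatorname{Re}v\ge\delta(\zeta)+\delta(z)+c|\eta|^2$. Hence $\lambda\ge1/2$ and
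$$
|v|\sim\delta(\zeta)+\delta(z)+|\eta|^2+|\partial\rho(\zeta)\eta|.
$$
Up to bounded factors, $|v|$ is thus symmetric in $\zeta$ and $z$, and constant when $\zeta$ moves in an ellipsoid $B(\zeta',r_0)$. If $|X|_z\le1$, then $|X|\le\delta(z)^{1/2}$ and $|\partial\rho(\zeta)X|\lesssim\delta(z)+|\eta|\delta(z)^{1/2}$. It follows that
\begin{equation}\label{comp}
|\eta|_\zeta\lesssim\lambda,\qquad |X|_\zeta\lesssim\lambda\,(\delta(z)/|v|)^{1/2}|X|_z.
\end{equation}
We also use the standard estimate, see, e.g., \cite{Be},
\begin{equation}\label{FR}
\int_D\frac{\delta(\zeta)^a\,dV(\zeta)}{|v|^{n+1+a+b}}\lesssim\delta(z)^{-b},\qquad a>-1,\ b>0.
\end{equation}
Let $\dist$ denote the path distance of the metric \eqref{metric}.

\begin{lma}\label{distance}
There is $c>0$ such that $\delta(z)\delta(\zeta)/|v|^2\lesssim e^{-c\dist(z,\zeta)}$.
\end{lma}

\begin{proof}
Let $t=c'|v|$, with $c'$ so small that always $t\le1/2$. Since $\delta$ is concave, $\delta((1-s)z)\gtrsim\delta(z)+s$ for $0\le s\le t$. The segment from $z$ to $(1-t)z$ therefore has length $\lesssim\log(1+t/\delta(z))$, and similarly for $\zeta$. On the segment from $(1-t)z$ to $(1-t)\zeta$ we have $\delta\gtrsim t$ and $|\partial\rho\cdot\eta|+|\eta|^2\lesssim t$, so its length is bounded. Adding the three lengths gives the lemma.
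\end{proof}

We recall the formalism of \cite{A1}. Fix $z$, let $\iota$ be interior multiplication by $\sum\eta_j\partial/\partial\zeta_j$, and put $\nabla=\iota-\dbar$. This is an antiderivation on forms in $\zeta$, and $\nabla^2=0$. Let $b=\partial|\eta|^2/|\eta|^2$ and let $\beta=\sum_{j=0}^{n-1}b\w(\dbar b)^j$ be the Bochner--Martinelli form. Then $\nabla\beta=1-(2\pi i)^n[z]$. Thus, for a smooth form $U=\sum U_{j,j}$ with compact support,
\begin{equation}\label{kopp}
\int U=(2\pi i)^nU_{0,0}(z)+\int\beta\w\nabla U.
\end{equation}
Let $\omega=\dbar(\partial\rho/\delta)$, so that $|\omega|_\zeta\lesssim1$. The weight of Berndtsson and Andersson \cite{BA},
\begin{equation}\label{weight}
W=\Big(1+\nabla\frac{\partial\rho}{\delta}\Big)^{-N}=\sum_{j=0}^n\binom{N+j-1}{j}\Big(\frac{\delta(\zeta)}{v}\Big)^{N+j}\omega^j,
\end{equation}
satisfies $\nabla W=0$ and $|W|_\zeta\lesssim\lambda^{-N}$, and $W_{0,0}=1$ at $\zeta=z$.

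\section{Division on small ellipsoids}\label{division}

In this section $K\subset\Omega$ is compact and convex with non-empty interior. We write ellipsoids as $\zeta+A\B$, where $A$ is an invertible matrix. We begin with a Bernstein inequality of a well-known kind, cf.\ \cite{RY}.

\begin{lma}\label{growth}
Let $Y\subset\Ok(\Omega)$ be a finite-dimensional space. There are $m$ and $C$ such that for $g\in Y$, $z\in K$, and $\zeta+A\B\subset K$,
$$
|g(z)|\le C\big(1+|A^{-1}(z-\zeta)|\big)^m\sup_{\zeta+A\B}|g|.
$$
\end{lma}

\begin{proof}
Write $g(x+se)=\sum c_j(y)s^j$. Here $y=(g,x,e)$ lies in the compact set where $g$ has norm $1$ in $Y$, $x\in K$, and $|e|=1$. At a point $y_0$ the ideal generated by all the $c_j$ is generated by finitely many, say $c_0,\ldots,c_l$. By Krull's intersection theorem, $g(x+se)$ is a holomorphic combination of these near $(y_0,0)$.

Let $M(t)=\sup_{|s|\le t}|g(x+se)|$. For some $t_1>0$ and all $y$ near $y_0$ we get $M(2t_1)\lesssim\max_{j\le l}|c_j(y)|\lesssim M(t_1)$. By the three circles theorem, $M(2t)\le C'M(t)$ for all $t\le t_1$. By compactness, $t_1$ and $C'$ can be taken independent of $y$.

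Now consider the complex line through $\zeta$ and $z$. Double the disc that the ellipsoid cuts out, until it contains $z$ or has radius at least $t_1$. In the latter case, continue to $z$ through a chain of at most $1+\operatorname{diam}K/t_1$ discs of radius $t_1$.
\end{proof}

Composing with linear functionals, we get the same inequality for vector-valued functions. The constants do not depend on the norm on the target.

Let $G$ be a holomorphic matrix in $\Omega$ with $s$ rows, and let $\M=\im G\subset\Ok^s$. Let $T$ be the open set of all $t=(\zeta,A,L)$ such that $\zeta+A\overline\B\subset\Omega$. Here $A$ and $L$ are square matrices of sizes $n$ and $s$, possibly singular. Put
$$
G_t(w)=LG(\zeta+Aw),\quad w\in\B,\qquad\Delta(t)=\det A\det L.
$$

We use the local flattening theorem \cite{HLT}, \cite[\S4]{Hi}. \emph{Let $V\to T$ be a morphism of complex spaces with $T$ reduced, and let a compact subset of the fiber over $t_0$ be given. Then there are finitely many maps $T_\alpha\to T$, each composed of local blow-ups with nowhere dense centers, such that the strict transforms of $V$ are flat over $T_\alpha$ at all points above the compact set. Moreover, there are compact sets in the $T_\alpha$ whose images cover a neighborhood of $t_0$.}

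\begin{lma}\label{flat}
Assume that $t_\nu\to t_0$ in $T$ and $\Delta(t_\nu)\ne0$. After passing to a subsequence, there are a complex space $T'$, a holomorphic map $\pi\colon T'\to T$, points $\tau_\nu\to\tau_0$ with $\pi(\tau_\nu)=t_\nu$, and an integer $l$, with the following property. If
$$
\N=\{x\in\Ok^s_{T'\times\B};\ \Delta^lx\in\im G_{\pi(\cdot)}\},
$$
then $\Ok^s/\N$ is flat over $T'$ at each point of $\{\tau_0\}\times\frac34\overline\B$.
\end{lma}

\begin{proof}
Let $\F$ be the cokernel of $G_t(w)$ on $T\times\B$. Where $\Delta\neq0$ it is flat over $T$, since in the coordinates $(t,\zeta+Aw)$ it is isomorphic to the pull-back of $\Ok^s/\M$. Apply the theorem to the space with structure sheaf $\Ok\oplus\F$, where $\F^2=0$. We get $\pi$, the points $\tau_\nu$, and a quotient $\F'$ of $\pi^*\F$ that is flat at the points in question.

The kernel of $\pi^*\F\to\F'$ is locally annihilated by nonzerodivisors of $\Ok_{T'}$. It therefore vanishes where $\pi^*\F$ is flat, so near our compact set it is annihilated by some $\Delta^l$. On the other hand $\Delta$ is a nonzerodivisor on $T'$, because $\pi$ is a local isomorphism on a dense open set. By flatness it is a nonzerodivisor on $\F'$. Thus $\F'=\Ok^s/\N$ at these points.
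\end{proof}

Let $V^m$ be the space of all $Gp$, where $p$ is a column of polynomials of degree at most $m$.

\begin{prop}\label{div}
For each $\kappa\ge1$ there are $m$, $\epsilon>0$, and $C$ such that the following holds. Let $A$ and $L$ be invertible and assume that
$$
B=\zeta+A\B\subset K,\qquad|A|\le1,\quad|L|\le1,\qquad|\det A\det L|\ge|A|^\kappa/\kappa.
$$
Then there are $g_1,\ldots,g_m\in V^m$ with $\sup_B|Lg_i|\le C$, and linear operators $S_i\colon H^\infty(B)^s\to H^\infty(\zeta+\epsilon A\B)$ with $\sup|S_ih|\le C\sup_B|Lh|$, such that $h=\sum(S_ih)g_i$ whenever $h$ is a section of $\M$.
\end{prop}

\begin{proof}
Otherwise there are admissible $t_\nu$ for which the statement fails with $(m,\epsilon,C)=(\nu,1/\nu,\nu)$. We may assume that $t_\nu$ converges and apply Lemma~\ref{flat}. It is enough to find constants that work for all large $\nu$. We use the variable $w$, and we replace $h$ by $Lh$.

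Let $R=\Ok_{T',\tau_0}$. The homomorphism
$$
R\{u\}[w]/(u-Aw)\to R\{w\},\qquad u\mapsto Aw,
$$
is flat. In fact, after localizing the first ring at the origin, both rings are Noetherian with completion $\hat R[[w]]$. The matrix $LG(\zeta+u)$ is defined over the first ring, and the colon module that defines $\N$ commutes with flat extensions. Thus $\N$ is generated at $(\tau_0,0)$ by the columns of a matrix $g(\tau,w)$ such that
\begin{equation}\label{gen}
\Delta^lg(\tau,w)=G_{\pi(\tau)}(w)\,p(\tau,Aw,w),
\end{equation}
where $p(\tau,u,w)$ is a polynomial in $w$ and holomorphic in $(\tau,u)$ near $(\tau_0,0)$.

Let the columns of $\gamma(\tau,w)$ generate the relations among the columns of $g$. Write $g_\nu,\gamma_\nu$ for the values at $\tau_\nu$. By flatness, $\ker g_0=\im\gamma_0$ at $w=0$. We now use Douady's theorem on privileged neighborhoods \cite[\S7]{Dy}. It says that there are arbitrarily small closed polydiscs $\mathsf P$ around $0$ on which a given finite free resolution gives a split exact complex of Banach spaces; the spaces consist of the functions that are continuous on $\mathsf P$ and holomorphic inside. Hence there are bounded operators with $\sigma g_0+\gamma_0\sigma'=I$.

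For large $\nu$ the operator $\Theta=\sigma g_\nu+\gamma_\nu\sigma'$ is close to $I$. It preserves $\ker g_\nu$, and by the Neumann series so does $\Theta^{-1}$. Applying $g_\nu\Theta^{-1}$ to the definition of $\Theta$, we get
$$
g_\nu=g_\nu Sg_\nu,\qquad S=\Theta^{-1}\sigma,
$$
and $S$ is bounded uniformly in $\nu$. If $\mathsf P$ is small, then $G_{\pi(\cdot)}$ factors through $g$ near $\{\tau_0\}\times\mathsf P$. By Theorem~B every section $h$ of $\im G_{t_\nu}$ over $\B$ is then in the range of $g_\nu$ on $\mathsf P$, so $h=g_\nu Sh$.

It remains to replace the columns of $g_\nu$ by elements of $V^m$. Define $\tilde g_\nu$ by \eqref{gen}, with $p$ replaced by its Taylor polynomial of degree $j$ in $u$. We may assume that $p$ is holomorphic and bounded for $|u|\le2\sup_{\mathsf P}|w|$. If $j\ge\kappa l$, then $e=\tilde g_\nu-g_\nu$ satisfies
$$
\sup_{\mathsf P}|e|\lesssim|\Delta(t_\nu)|^{-l}(|A_\nu|/2)^j\le\kappa^l2^{-j}.
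$$
The columns of $e$ are in the range of $g_\nu$, so $\tilde g_\nu=g_\nu(I+Se)$, with $S$ applied to each column. Fix $j$ so large that $|Se|\le1/2$. Then $h=\tilde g_\nu(I+Se)^{-1}Sh$ on $\mathsf P$. In the variable $z$ the columns of $\tilde g_\nu$ lie in $LV^m$ for a fixed $m$. They are uniformly bounded on $\mathsf P$, and hence on $\B$ by Lemma~\ref{growth}.
\end{proof}

We also need the uniform Artin--Rees lemma, cf.\ \cite{DO}. It is a quick consequence.

\begin{cor}\label{AR}
Let $\mathcal A\subset\mathcal E$ be coherent sheaves on an open set in $\C^n$. Locally there is a number $c$ such that $\mathcal A_x\cap\m_x^{j+c}\mathcal E_x\subset\m_x^j\mathcal A_x$ for all $x$ and $j$.
\end{cor}

\begin{proof}
Lifting to a free module, we may assume that $\mathcal E=\Ok^s$ and $\mathcal A=\im G$. Use Proposition~\ref{div} with $\zeta=x$, $A=tI$, and $L=I$. By Lemma~\ref{growth}, $g_i=Gp_i$ with $|p_i|\lesssim t^{-c}$ for a fixed $c$. If $h\in\mathcal A_x$ vanishes to order $j+c$, we get solutions of $Ga=h$ that are $O(t^j)$ on the ball of radius $\epsilon t$. Their $(j-1)$-jets at $x$ tend to $0$ with $t$. The jets of all solutions form a finite-dimensional affine space, so one of them is $0$.
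\end{proof}

\section{An extension operator}\label{ext}

Fix a coherent ideal sheaf $\I$ in $\Omega$ and $0<r\le r_0$. We construct spaces $V_0=\C,V_1,\ldots,V_{n+1}$, where $V_k$ is a finite-dimensional space of holomorphic maps $\Omega\to V_{k-1}$. Evaluation gives morphisms
$$
f_k\colon\Ok\otimes V_k\to\Ok\otimes V_{k-1},\qquad f_k(z)\xi=\xi(z).
$$
Put $\M_1=\I$ and $\M_{k+1}=\ker f_k$. We identify $\xi\in V_k$ with the scalar function $\xi(z_1,\ldots,z_k)=\xi(z_k)(z_{k-1})\cdots(z_1)$, and we let $\|\xi\|_\zeta$ be its supremum norm on $B(\zeta,r_0)^k$. Lemma~\ref{growth}, applied in each variable, gives
\begin{equation}\label{xi}
|\xi(z_1,\ldots,z_k)|\lesssim\|\xi\|_\zeta\prod(1+|z_i-\zeta|_\zeta)^m
\end{equation}
for $z_i$ in a fixed neighborhood of $\overline D$. In particular $\|\xi\|_{\zeta}\sim\|\xi\|_{\zeta'}$ when $\zeta'\in B(\zeta,r_0)$. Moreover, for a fixed norm $|\xi|$ on $V_k$,
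\begin{equation}\label{temp}
\delta(\zeta)^{km}|\xi|\lesssim\|\xi\|_\zeta\lesssim|\xi|.
\end{equation}

\begin{lma}\label{res}
One can choose $V_k\subset\M_k(\Omega)$ and radii $r/8=\varrho_0>\cdots>\varrho_{n+1}>0$ with the following property. For each $\zeta\in D$ there is a linear operator
$$
S_{k,\zeta}\colon H^\infty\big(B(\zeta,\varrho_{k-1}/4),V_{k-1}\big)\to H^\infty\big(B(\zeta,\varrho_k),V_k\big)
$$
such that $f_kS_{k,\zeta}h=h$ for sections $h$ of $\M_k$. These operators are bounded for the norms $\|\cdot\|_\zeta$, uniformly in $\zeta$.
\end{lma}

\begin{proof}
Assume that $V_{k-1}$ and $\varrho_{k-1}$ are chosen. After shrinking $\Omega$ we have $\M_k=\im G$ for some $G$. Write $B(\zeta,\varrho_{k-1}/4)=\zeta+A\B$. Then $|A|\le\delta(\zeta)^{1/2}$ and $|\det A|\gtrsim\delta(\zeta)^{(n+1)/2}$. The norm $\|\cdot\|_\zeta$ on $V_{k-1}$ is uniformly comparable to a Hermitian norm $|L\,\cdot|$. By \eqref{temp} we can take $|L|\le1$, with $|\det L|$ bounded below by a constant times a power of $\delta(\zeta)$. Hence Proposition~\ref{div} applies with one $\kappa$ for all $\zeta$. Let $V_k=V^m$, $\varrho_k=\epsilon\varrho_{k-1}/4$, and $S_{k,\zeta}h=\sum(S_ih)\otimes g_i$. By Lemma~\ref{growth}, $\|g_i\|_\zeta\lesssim1$.
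\end{proof}

Since $V_k\subset\M_k(\Omega)$, each $\xi\in V_k$ vanishes when $z_i=z_{i+1}$ for some $i$. As a function of $z_1$ it lies in $V_1\subset\I(\Omega)$. This allows us to write down Hefer forms, in the sense of \cite{A1}, that commute with affine changes of variables. Let $H_0=1$, and for $\xi\in V_k$ let
$$
H_k\xi=\sum_{j_1,\ldots,j_k}\Big(\int\frac{\partial^k\xi}{\partial z_{1,j_1}\cdots\partial z_{k,j_k}}(z+s_1\eta,\ldots,z+s_k\eta)\,ds\Big)\,d\zeta_{j_k}\w\cdots\w d\zeta_{j_1}.
$$
The integral is taken over $0\le s_1\le\cdots\le s_k\le1$.

\begin{lma}\label{hefer}
We have
\begin{equation}\label{hef}
\iota H_k\xi=H_{k-1}f_k(\zeta)\xi+J_k\xi,
\end{equation}
where $J_k\xi=\sum g_a(z)J_k^a\xi$, the $g_a$ form a basis of $V_1$, and the $J_k^a\xi$ are holomorphic in $\Omega\times\Omega$. For some $m'$, all $\zeta,z\in D$, and all vectors $X$, acting in the variable $z$,
$$
|H_k\xi|_\zeta+|J_k\xi|_\zeta\lesssim\lambda^{m'}\|\xi\|_\zeta,\qquad|XH_k\xi|_\zeta\lesssim\lambda^{m'}\|\xi\|_\zeta|X|_\zeta.
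$$
\end{lma}

\begin{proof}
Contracting $d\zeta_{j_i}$ gives the sign $(-1)^{k-i}$ and turns the derivative in $z_i$ into $\partial/\partial s_i$. Integrate in $s_i$ from $s_{i-1}$ to $s_{i+1}$, where $s_0=0$ and $s_{k+1}=1$. For $1\le i<k$, the two terms on the face $s_i=s_{i+1}$ add up to derivatives of the restriction of $\xi$ to $z_i=z_{i+1}$, so they cancel. The face $s_k=1$ gives $H_{k-1}f_k(\zeta)\xi$. On the face $s_1=0$ we have $z_1=z$ and no derivative in $z_1$; this term is $J_k\xi$.

By \eqref{comp}, the points $y$ of the segment $[z,\zeta]$ satisfy $|y-\zeta|_\zeta\lesssim\lambda$. The estimates follow from \eqref{xi} and Cauchy's inequalities on the ellipsoids $y+\{|X|_\zeta<c\}$.
\end{proof}

Fix $\theta>0$ much smaller than $\varrho_{n+1}$. A standard covering argument gives points $\zeta_j$ and a smooth partition of unity $\chi_j$ in $D$, with $\supp\chi_j\subset B(\zeta_j,\theta)$ and $|d\chi_j|_\zeta\lesssim1$, such that the $B(\zeta_j,r_0)$ have bounded overlap. For a family of functions $F_j\in H^\infty(B(\zeta_j,r/8))$ put
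$$
a(\zeta)=\sum_{j;\ \zeta\in\supp\chi_j}\sup|F_j|.
$$

\begin{prop}\label{kernel}
Let $N_0>0$. To each family $(F_j)$ one can associate, linearly, an $(n,n)$-form $\K(\zeta,z)$ that is holomorphic in $z\in D$ and satisfies
\begin{equation}\label{kest}
|\K|\lesssim a\lambda^{-N_0}d\mu,\qquad|X\K|\lesssim a\lambda^{-N_0}\big(\delta(z)/|v|\big)^{1/2}|X|_z\,d\mu.
\end{equation}
If all the $F_j$ represent one section $\phi$ of $\Ok/\I$, and $a\delta^{N_0}\in L^1(\mu)$, then $\int_D\K(\cdot,z)$ represents $\phi$ in $D$.
\end{prop}

\begin{proof}
We define \v Cech cochains $c^k$ with values in $V_k$, for tuples $(j_0,\ldots,j_k)$ such that the sets $\supp\chi_{j_i}$ have a common point. Let $c^0_j=F_j$ and
$$
c^k_{j_0\ldots j_k}=S_{k,\zeta_{j_0}}(\check\delta c^{k-1})_{j_0\ldots j_k}\quad\text{on }B(\zeta_{j_0},\varrho_k).
$$
Since $\theta$ is small, all terms of the coboundary are defined on $B(\zeta_{j_0},\varrho_{k-1}/4)$. Put
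\begin{equation}\label{Phi}
\Phi_k=\sum c^k_{j_0\ldots j_k}\,\chi_{j_0}\,\dbar\chi_{j_1}\w\cdots\w\dbar\chi_{j_k},\qquad0\le k\le n.
\end{equation}
By Lemma~\ref{res} the norm of $\Phi_k$ at $\zeta$ is $\lesssim a(\zeta)$. Let $\varepsilon_k=(-1)^{k(k-1)/2}$ and
$$
\Gamma=\sum_{k=0}^n\varepsilon_kH_k\Phi_k,\qquad\K=(2\pi i)^{-n}(\Gamma\w W)_{n,n}.
$$
If $N$ in \eqref{weight} is large, then \eqref{kest} follows from Lemma~\ref{hefer} and \eqref{comp}, since $|Xv|/|v|\le|X|_\zeta/\lambda$.

Assume now that the $F_j$ represent $\phi$. Then $\check\delta c^0$ is a section of $\M_1$. By induction $\check\delta c^{k-1}$ is a section of $\M_k$ and $f_kc^k=\check\delta c^{k-1}$. Since $\sum\chi_j=1$ and $\sum\dbar\chi_j=0$, we get
$$
f_k\Phi_k=\dbar\Phi_{k-1}.
$$
Thus $\Phi$ satisfies the same equation as the current $\phi R$ in \cite{A2}. We have $\dbar(H_k\Phi_k)=(-1)^kH_k\dbar\Phi_k$, so \eqref{hef} gives
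$$
\nabla\Gamma=\sum_{k\ge1}\varepsilon_kJ_k\Phi_k=\sum g_a(z)\Gamma^a,
$$
with smooth forms $\Gamma^a$.

By \eqref{temp} we can take $N$ so large that the Euclidean coefficients of $\Gamma\w W$ and $\Gamma^a\w W$ are $O(a\delta^{N_0-n})$, locally uniformly in $z$. We can then apply \eqref{kopp} to $\Gamma\w W$, by cutting off near $\partial D$ and passing to the limit. The result is
$$
\int_D\K=\Phi_0(z)+(2\pi i)^{-n}\sum g_a(z)\int_D\beta\w\Gamma^a\w W.
$$
The last integrals are smooth in $z$, and locally $\Phi_0-F_j=\sum\chi_i(F_i-F_j)$. Hence the holomorphic function $\int\K-F_j$ lies in $\I\cdot C^\infty$. Take Taylor series at a point and drop the antiholomorphic terms. We see that the function lies in the completion of $\I$, and hence in $\I$ by Krull's theorem.
\end{proof}

The same construction gives an approximation theorem.

\begin{prop}\label{dense}
Every section $F\in L^2(D)$ of $\I$ is an $L^2$-limit of sections of $\I$ that are defined in neighborhoods of $\overline D$.
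\end{prop}

\begin{proof}
Start with $c^0_j=S_{1,\zeta_j}F$, and let $c^k=S_{k+1,\zeta_{j_0}}\check\delta c^{k-1}$. Then \eqref{Phi} defines $V_{k+1}$-valued forms $\Psi_k$ with $f_1\Psi_0=F$ and $f_{k+1}\Psi_k=\dbar\Psi_{k-1}$. Their norms at $\zeta$ are $\lesssim a(\zeta)$, where now $a(\zeta)=\sup_{B(\zeta,r)}|F|$. By the mean value inequality $a\in L^2$. From \eqref{hef} we get
$$
\nabla\sum_{k=0}^n\varepsilon_{k+1}H_{k+1}\Psi_k=F(\zeta)+\sum_{k=0}^n\varepsilon_{k+1}J_{k+1}\Psi_k.
$$
Multiply by $W$ and integrate. By Stokes' theorem and \eqref{kopp},
$$
(2\pi i)^nF(z)=-\int_D\sum_{k=0}^n\varepsilon_{k+1}J_{k+1}\Psi_k\w W.
$$
The integral over $\{\delta\ge t\}$ is a section of $\I$ near $\overline D$. The remainder is $\lesssim\int_{\delta<t}a\lambda^{-n-1}d\mu$, which tends to $0$ in $L^2$ by \eqref{FR} and Schur's test.
\end{proof}

\section{Functionals carried by finite sets}\label{finite}

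In this section $Z$ is reduced and $\I$ is its ideal sheaf. Let $\Ow$ be the coherent sheaf of weakly holomorphic functions on $Z$. We say that a functional is \emph{carried} by a finite set if it is a linear combination of evaluations at points of that set.

\begin{lma}\label{points}
For each $j$ there is $k$ with the following property. For every $x\in Z\cap\overline D$ there are sets $S_\epsilon\subset Z_{reg}$ of at most $k$ points, tending to $x$ as $\epsilon\to0$, such that each linear functional on $\Ow_x/\m_x^j\Ow_x$ or on $\Ok_{Z,x}/\m_x^j\Ok_{Z,x}$ is a limit of functionals carried by $S_\epsilon$. The convergence is uniform on functions that are bounded by $1$ in a given neighborhood of $x$.
\end{lma}

\begin{proof}
By compactness we may work locally. By Corollary~\ref{AR}, a functional on $\Ok_{Z,x}/\m_x^j\Ok_{Z,x}$ is induced by one on $\Ow_x/\m_x^{j+c}\Ow_x$, so it is enough to consider $\Ow$. This sheaf splits according to the dimensions of the components. We may therefore assume that $Z$ is an $e$-sheeted branched covering $\pi\colon Z\to Y\subset\C^d$, and that a linear function $u$ separates the points of a generic fiber. The map
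$$
\operatorname{Tr}\psi(y)=\Big(\sum_{\pi(z)=y}\psi(z)u(z)^i\Big)_{0\le i<e}
$$
is an injective morphism $\pi_*\Ow\to\Ok_Y^e$.

Let $y=\pi(x)$, and regard $\Ow_x$ as a direct summand of $(\pi_*\Ow)_y$. By Corollary~\ref{AR}, $\psi\in\m_x^j\Ow_x$ as soon as $\operatorname{Tr}\psi$ vanishes to order $j+c$ at $y$. Our functionals are thus combinations of derivatives of $\operatorname{Tr}\psi$ at $y$ of order less than $j+c$. These derivatives are limits of divided differences on grids of mesh $\epsilon$ with $(j+c)^d$ nodes. Place the grids generically near $y$, and let $S_\epsilon$ consist of the points near $x$ above the nodes.
\end{proof}

\begin{prop}\label{strong}
There is $k$ such that every function $\phi$ on $Z\cap D$ with $\|\phi\|_{(k)}<\infty$ is strongly holomorphic.
\end{prop}

\begin{proof}
If $k\ge3$, then $\phi$ is continuous. Along any holomorphic disc in $Z$ its second divided differences are locally bounded, so its difference quotients converge. Hence $\phi$ is weakly holomorphic.

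Given $j$, take $k$ and $S_\epsilon$ from Lemma~\ref{points}. Choose uniformly bounded $F_\epsilon\in H^\infty(D)$ that equal $\phi$ on $S_\epsilon$, and let $F$ be a normal limit. Every functional on $\Ow_x/\m_x^j\Ow_x$ vanishes on $\phi-F$. Thus the class $s$ of $\phi$ in $\mathcal Q=\Ow/\Ok_Z$ lies in $\m_x^j\mathcal Q_x$ for every $x\in D$.

Near any point of $\overline D$ the sheaf $\mathcal Q$ has a finite filtration whose quotients $\mathcal Q_i/\mathcal Q_{i-1}$ are structure sheaves of reduced varieties. Take $j$ larger than the constants in Corollary~\ref{AR} for all the inclusions $\mathcal Q_i\subset\mathcal Q$, over a finite cover of $\overline D$. If $s$ is a section of $\mathcal Q_i$, then it lies in $\m_x\mathcal Q_{i,x}$ for all $x$. Its image in $\mathcal Q_i/\mathcal Q_{i-1}$ then vanishes at each point, and so it is zero. By descending induction $s=0$.
\end{proof}

The next lemma lifts a functional from the special fiber of a flat family to finite subschemes of the nearby fibers. The proof is a d\'evissage in the manner of Raynaud and Gruson \cite{RG}.

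\begin{lma}\label{lift}
Let $R$ be a local analytic algebra and let $\F$ be a finite $R\{w\}$-module that is flat over $R$. Let $\ell_0$ be a linear functional on $\F_0=\F\otimes_R\C$ that vanishes on $(w)^j\F_0$. Then $\ell_0$ lifts to an $R$-linear map $\ell\colon\F\to R$ that vanishes on $\mathfrak a\F$, for some ideal $\mathfrak a$ such that $R\{w\}/\mathfrak a$ is finite over $R$.
\end{lma}

\begin{proof}
We use induction on the number $n$ of variables. If $n=0$, then $\F$ is free and the statement is clear.

Otherwise choose elements of $\F$ whose images form a maximal linearly independent set in the $\C\{w\}$-module $\F_0$. Multiply them by $w_1^j$, and let $\F'$ be the quotient of $\F$ by the submodule that the products generate. Then $\F'$ is the cokernel of a map from a free module to $\F$ that is injective on the special fiber. By \cite[Theorem~22.5]{Ma} it is flat over $R$. Moreover, $\ell_0$ factors through $\F'_0$, which is a torsion module.

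After a linear change of coordinates, $\F'$ is finite over $R\{w_1,\ldots,w_{n-1}\}$ by the Weierstrass finiteness theorem. The induction hypothesis gives a lifting $\ell\colon\F'\to R$ and an ideal $\mathfrak a'$. Compose $\ell$ with $\F\to\F'$, and let $\mathfrak a$ be the annihilator in $R\{w\}$ of the finite $R$-module $\F'/\mathfrak a'\F'$.
\end{proof}

For an ellipsoid $B\subset D$, define $\|F\|_{(k),B}$ as in the introduction, with $B$ in place of $D$.

\begin{prop}\label{small}
For every $\vartheta>0$ there is $k$ with the following property. If $B=\zeta+A\B\subset D$, $F$ is holomorphic in $B$, $|F|\le1$, and $\|F\|_{(k),B}\le1/k$, then in $\zeta+\frac12A\B$ the function $F$ is congruent modulo $\I$ to a holomorphic function bounded by $\vartheta$.
\end{prop}

\begin{proof}
Otherwise there are $B_\nu$ and $F_\nu$ for which the statement fails with $k=\nu$. Pass to a subsequence and apply Lemma~\ref{flat}, with $L=1$ and with $G$ a row of generators of $\I$. We may assume that $F_\nu\to F_0$ locally uniformly, as functions of $w\in\B$. Let $g_i(\tau,w)$ generate $\N$ near $\{\tau_0\}\times\frac34\overline\B$. Since $\Delta(t_\nu)\neq0$, the functions $g_i(\tau_\nu,\cdot)$ are sections of the rescaled ideal $\I_\nu=\im G_{t_\nu}$.

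We claim that $F_0$ lies in the ideal generated by the $g_i(\tau_0,\cdot)$ at each point of $\frac34\B$. Granted this, $F_0=\sum b_ig_i(\tau_0,\cdot)$ in $\frac34\B$ by Theorem~B. Then $F_\nu-\sum b_ig_i(\tau_\nu,\cdot)\to0$ uniformly in $\frac12\B$, which is a contradiction.

To prove the claim, center the coordinates at the point in question. Let $R=\Ok_{T',\tau_0}$ and $\F=R\{w\}/\N$. By Krull's theorem it is enough to show that $\ell_0(F_0)=0$ for every $\ell_0$ as in Lemma~\ref{lift}. Take $\ell$ and $\mathfrak a$ from that lemma. The ideal $\mathfrak a$ contains Weierstrass polynomials $q_i\in R[w_i]$, $i=1,\ldots,n$. Let $q$ be the product of their degrees.

For large $\nu$, define $\ell_\nu(F)$ as follows. Take the remainder of $F$ on division by the $q_i(\tau_\nu,w_i)$, and replace each monomial $w^\gamma$ in it by $\ell(w^\gamma)(\tau_\nu)$. The remainder is given by Cauchy integrals over a fixed small torus, so $\ell_\nu\to\ell_0$ in the dual norm of $H^\infty(\B)$. The map $\ell$ vanishes on the finitely many products of the entries of $G_{\pi(\cdot)}$ with the monomials that occur in remainders. Hence $\ell_\nu$ vanishes on $\I_\nu+(q_1,\ldots,q_n)$ for large $\nu$.

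In the original coordinates, $\ell_\nu$ is therefore a sum of at most $q$ functionals on spaces $\Ok_{Z,x}/\m_x^q\Ok_{Z,x}$, with $x\in Z\cap B_\nu$. By Lemma~\ref{points} it is a norm limit of functionals carried by $k'$ points of $Z\cap B_\nu$, where $k'$ does not depend on $\nu$. Thus
$$
|\ell_\nu(F_\nu)|\le\|\ell_\nu\|\,\|F_\nu\|_{(k'),B_\nu}\to0,
$$
and so $\ell_0(F_0)=0$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{local}]
Necessity follows from the mean value inequality. For the converse, let $F_j$ be the representative of $\phi$ with least $L^2$-norm in $B(\zeta_j,r/4)$. It depends linearly on $\phi$, and $a(\zeta)\lesssim\|\phi\|_{\zeta,r}$. Take $N_0>n+2+|\alpha|$ in Proposition~\ref{kernel} and put $E\phi=\int\K$. Then $E\phi$ represents $\phi$. For $p<\infty$ the required estimate follows from \eqref{kest}, \eqref{FR}, and Schur's test.

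Now let $p=\infty$, and assume that $\|\phi\|_{\zeta,r}\le1$ for all $\zeta$. We may assume that the zero set $Z$ of $\I$ meets $D$. If $B(\zeta_j,r/4)$ misses $Z$, then $F_j=0$. Thus $a$ is supported within bounded distance of $Z$. We write
$$
\lambda^{-N_0}\Big(\frac{\delta(z)}{|v|}\Big)^{1/2}=\Big(\frac{\delta(z)\delta(\zeta)}{|v|^2}\Big)^{1/4}\cdot\frac{\delta(z)^{1/4}\delta(\zeta)^{N_0-1/4}}{|v|^{N_0}}.
$$
By Lemma~\ref{distance}, the first factor is $\lesssim e^{-c\dist(z,Z)/4}$ on the support of $a$. By \eqref{FR}, the second factor has bounded integral with respect to $\mu$. Hence \eqref{kest} gives
\begin{equation}\label{decay}
|dE\phi|_z\lesssim e^{-c\dist(z,Z)/4}.
\end{equation}

Let $l=\dist(z,Z)$, and join $z$ to a point $x\in Z\cap D$ by a path of length at most $l+1$. After arclength $s$ the distance to $Z$ is at least $l-s$. Since $|E\phi(x)|\le1$, it follows from \eqref{decay} that
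$$
|E\phi(z)|\le1+C\int_0^{l+1}e^{-c(l-s)/4}\,ds\le C'.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The condition is clearly necessary. Assume first that $D$ is strictly convex, and let $D_\tau=\{\rho<-\tau\}$ for small $\tau>0$. The estimates in Section~\ref{prel} are uniform in $\tau$, and so are the numbers $\kappa$ in the proof of Lemma~\ref{res}. Hence Theorem~\ref{local}, with $p=\infty$ and $r=r_0/2$, holds in $D_\tau$ with a constant $C_0$ that does not depend on $\tau$. Choose $k$ large enough for Proposition~\ref{strong}, and for Proposition~\ref{small} with $\vartheta=1/(2C_0)$.

Let $\|\phi\|_{(k)}<\infty$. Then $\phi$ is strongly holomorphic, so it extends holomorphically to $D$. Thus it has a bounded extension to $D_\tau$. Let $F_\tau$ be one with least supremum norm $m_\tau$.

Suppose that $m_\tau>k\|\phi\|_{(k)}$. Then Proposition~\ref{small} applies to $F_\tau/m_\tau$ in each ellipsoid $B(\zeta,r_0)$ of $D_\tau$. It gives $\|\phi\|_{\zeta,r_0/2}\le\vartheta m_\tau$ for all $\zeta\in D_\tau$, and so $m_\tau\le C_0\vartheta m_\tau=m_\tau/2$. This is absurd. Hence $m_\tau\le k\|\phi\|_{(k)}$, and a normal limit of the $F_\tau$ extends $\phi$ to $D$ with the same bound. In particular $\|\phi\|_{\zeta,r}\le k\|\phi\|_{(k)}$, so the linear operator in Theorem~\ref{local} has the required norm.

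For general $D$ we use Forn\ae ss' embedding theorem \cite{Fo}. It gives a closed embedding $\psi$ of a small Stein neighborhood of $\overline D$ into some $\C^{n'}$, and a smoothly bounded strictly convex domain $D'$, such that $\psi^{-1}(D')=D$ and $\psi$ is transversal to $\partial D'$. By Henkin's theorem, each $F\in H^\infty(D)$ equals $F'\circ\psi$ for some $F'\in H^\infty(D')$ with $\sup|F'|\lesssim\sup|F|$. So the norm $\|\phi\|_{(k)}$ relative to $D'$ and $\psi(Z)$ is at most a constant times the one relative to $D$ and $Z$. It remains to extend $\phi$ to $D'$ and compose with $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pick}]
The kernel $(1-\langle z,w\rangle)^{-1}$ of the Drury--Arveson space has the Pick property, see \cite{AgM}. If the matrix is positive semidefinite, then $\phi$ therefore agrees at $x_1,\ldots,x_k$ with a multiplier of norm at most $c$. Such a multiplier is bounded by $c$, so $\|\phi\|_{(k)}\le c$.

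Conversely, Hartz, Richter, and Shalit \cite{HRS} proved that $\|F(T)\|\le C_{n,k}\sup_\B|F|$ for all polynomials $F$ and all commuting row contractions $T$ of size at most $k$. Apply this to the compression of the coordinate multipliers to the span of the kernel functions at $x_1,\ldots,x_k$. By bounded approximation it holds for all $F\in H^\infty(\B)$. If $F$ extends $\phi$, it says precisely that the matrix is positive semidefinite with $c=C_{n,k}\sup|F|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AD}]
If $\I$ is generated by $I$, then a section of $\I$ near $\overline\B$ is a holomorphic combination of generators of $I$. It is thus a uniform limit of elements of $I$. The last statement of the theorem now follows from Proposition~\ref{dense}.

Let $d=\dim(Z\cap\B)$. We may assume that $d\ge1$, since otherwise $P$ has finite rank. Take $\rho=|z|^2-1$, so that $v=1-\langle z,\zeta\rangle$. Let $Z'$ be the union of those $B(\zeta_j,r/2)$ for which $B(\zeta_j,r/4)$ meets $Z$. We first show that
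\begin{equation}\label{count}
\mu(Z'\cap\{\delta>t\})\lesssim t^{-d}.
\end{equation}
For this we may assume that $Z$ has pure dimension $e\le d$. The form $\omega'=i\partial\dbar(-\log\delta)$ is comparable to the metric \eqref{metric}. By Lelong's inequality in rescaled coordinates, $\int_{Z\cap B(\zeta_j,r)}(\omega')^e\gtrsim1$ for each $j$ that contributes to $Z'$. Let $\chi$ be a smooth convex increasing function that equals $-\log(-x)$ for $x\le-t$, and is affine with slope $O(1/t)$ for $x\ge-t/2$. By Stokes' theorem,
$$
\int_{Z\cap\{\delta>t\}}(\omega')^e\le\int_{Z\cap\B}\big(i\partial\dbar\chi(\rho)\big)^e\lesssim t^{-e}\int_{Z\cap\B}(i\partial\dbar\rho)^e.
$$
The last integral is finite. The ellipsoids have bounded overlap and bounded $\mu$-measure, so \eqref{count} follows.

Next we claim that an integral operator on $L^2(\B)$ is in $\mathcal S_q$ for all $q>2d$, provided that its kernel is bounded by a constant times
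\begin{equation}\label{sch}
\mathbf 1_{Z'}(\zeta)\,|v|^{-n-1/2}.
\end{equation}
Choose $s$ with $d/q<s<1/2$. The operator can be written $\Lambda\circ\delta^s\mathbf 1_{Z'}$, where $\Lambda$ has kernel $O(\delta(\zeta)^{-s}|v|^{-n-1+s})$. By \eqref{FR} and Schur's test with the function $\delta^{-1/2}$, $\Lambda$ is bounded. By \eqref{FR} we also have $\int|\Lambda(z,\zeta)|^2dV(z)\lesssim\delta(\zeta)^{-n-1}$. Thus $h\mapsto\Lambda\circ h$ maps $L^\infty$ into the bounded operators and $L^2(\mu)$ into $\mathcal S_2$. By interpolation it maps $L^q(\mu)$ into $\mathcal S_q$. Since $sq>d$, \eqref{count} shows that $\delta^s\mathbf 1_{Z'}\in L^q(\mu)$, which proves the claim.

We now let the extension operator act on $L^2(\B)$. Given $u\in L^2(\B)$, take its Bergman projection in the ellipsoid $B(\zeta_j,r/2)$. Let $F_j$ be the function of least $L^2$-norm in $B(\zeta_j,r/4)$ that is congruent to this projection modulo $\I$. On $B(\zeta_j,r/8)$ the function $|F_j|$ is at most a constant times the mean of $|u|$ over $B(\zeta_j,r/2)$. Put $Qu=\int\K$. By \eqref{kest}, $Q$ has a kernel that is $O(\mathbf 1_{Z'}(\zeta)|v|^{-n-1})$, so it is bounded from $L^2$ to $A^2$. Furthermore, $Q$ vanishes on $A^2_\I$, and $F-QF\in A^2_\I$ for all $F\in A^2$.

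Let $\Pi$ be the Bergman projection of $\B$, and regard $P$ as an orthogonal projection in $L^2$. The last two properties of $Q$ say that $Q\Pi=QP$ and $PQ\Pi=P$. Thus $Y=\Pi Q^*$ satisfies $PY=Y$ and $YP=P$. If $\psi$ is multiplication by $z_i$ or by $\bar z_i$, it follows that
$$
(1-P)\psi P=(1-P)[\psi,Y]P,\qquad[\psi,Y]=[\psi,\Pi]\mathbf 1_{Z'}Q^*+\Pi[Q,\bar\psi]^*.
$$
Since $|\zeta-z|\lesssim|v|^{1/2}$, the kernels of $[\psi,\Pi]\mathbf 1_{Z'}$ and $[Q,\bar\psi]$ are dominated by \eqref{sch}. Hence $(1-P)\psi P$ and its adjoint are in $\mathcal S_q$ for $q>2d$. Finally,
$$
[M_i,M_j^*]=P\bar z_j(1-P)z_iP-Pz_i(1-P)\bar z_jP,
$$
and this operator is in $\mathcal S_{q/2}$.
\end{proof}

\end{document}
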